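\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,enumitem,times}
\usepackage[letterpaper,margin=1.05in]{geometry}
\usepackage[hidelinks]{hyperref}
\setlist[enumerate]{noitemsep,topsep=1pt}

\newcommand{\A}{{\mathbb A}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\MGL}{\mathrm{MGL}}
\newcommand{\bpi}{\boldsymbol{\pi}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Th}{Th}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Sub}{Sub}
\DeclareMathOperator{\PT}{PT}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\colim}{colim}
\renewcommand{\setminus}{\smallsetminus}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
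\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{thmintro}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\theoremstyle{remark}
\newtheorem{remintro}[thmintro]{Remark}
\newtheorem{entry}[theorem]{}

\begin{document}
\title{{\bf On the Pontryagin--Thom construction\\ in unstable motivic homotopy theory}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the unstable Pontryagin--Thom theorem for smooth affine varieties over an infinite field. If $E$ is a vector bundle of positive rank on any smooth variety, then motivic homotopy classes of maps from a smooth affine variety $X$ to the Thom space of $E$ are the cobordism classes of smooth closed subvarieties of $X$ with normal bundle induced from $E$. There is no restriction on dimension or codimension, and the whole mapping space is described. As applications, we characterize the Chow classes of $X$ that are carried by smooth subvarieties, and we compute algebraic cobordism in characteristic $0$, in all bidegrees, by smooth embedded subvarieties. Over algebraically closed fields of characteristic $0$, we show that cycles on $X$ can be smoothed up to and including the middle dimension, where the projective statement fails.
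\end{abstract}

\begin{footnotesize}
\tableofcontents
\end{footnotesize}

\section{Introduction}
Let $M$ be a manifold and let $E$ be a rank $c$ vector bundle on a space $B$. The theorem of Pontryagin and Thom \cite{Thom} identifies homotopy classes of maps from $M$ to the Thom space of $E$ with cobordism classes of codimension $c$ submanifolds of $M$ whose normal bundle is induced from $E$. No relation between $c$ and $\dim M$ is required. When $\dim M$ is less than about $2c$, the Freudenthal suspension theorem makes these homotopy classes stable, and thus accessible to calculation. The two theorems work as a pair: the first turns geometry into unstable homotopy theory, and the second turns unstable homotopy theory into cohomology.

In algebraic geometry, the second member of the pair was supplied by Asok, Bachmann and Hopkins \cite{ABH}. As for the first, the purity theorem of Morel and Voevodsky \cite{MV} attaches a collapse map to every smooth subvariety. The difficulty is to go back. A map in the motivic homotopy category is defined by an infinite alternation of sheafification and $\A^1$-localization, and it has no evident preimage of the zero section.

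The known geometric descriptions of motivic Thom objects are mostly stable. They include the algebraic cobordism of Levine and Morel \cite{LM,LP,Lev}, the framed motives of Voevodsky, Garkusha and Panin \cite{GP}, and the models for infinite loop spaces of Thom spectra in \cite{EHKSY}. Unstably, the closest result concerns spheres. The sphere $S^{2c,c}$ is equivalent to a smooth affine quadric $Q_{2c}$ \cite{ADF}, to which the affine representability theorem for homogeneous spaces applies \cite{AHW2}. Asok and Fasel \cite{AF} used this to relate cohomotopy to framed ideals and Euler class groups. A general Thom space has no evident homogeneous model. Our purpose here is to prove the Pontryagin--Thom theorem for all of them.

Fix a field $k$, a smooth $k$-scheme $B$ and a rank $c$ vector bundle $E$ on $B$. An \emph{$E$-subvariety} of a smooth scheme $X$ is a triple $(W,\varphi,\tau)$. Here $W\subset X$ is a smooth closed subscheme of pure codimension $c$, possibly empty or disconnected, $\varphi:W\to B$ is a morphism, and $\tau$ is an isomorphism from $\varphi^*E^\vee$ to the conormal bundle of $W$. Two $E$-subvarieties are \emph{cobordant} if they are the fibers over $0$ and $1$ of an $E$-subvariety of $X\times\A^1$ that is transverse to both fibers. More generally, the $E$-subvarieties of $X\times\Delta^n$ that are transverse to all faces form a simplicial set $\Sub(X;E)$. Omitting $\varphi$ and $\tau$ gives a simplicial set $\Sub^c(X)$. We write $\MGL_c$ for the Thom space of the universal bundle of rank $c$.

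\begin{thmintro}[See Theorem~\ref{thm:main}]\label{intro:main}
Assume $k$ is infinite, $X$ is a smooth affine $k$-scheme and $c\ge1$. There are weak equivalences
\[
\Sub(X;E)\simeq\Map(X,\Th(E)),\qquad \Sub^c(X)\simeq\Map(X,\MGL_c).
\]
The collapse construction is a bijection from the set of cobordism classes of $E$-subvarieties of $X$ to the set $[X,\Th(E)]$ of motivic homotopy classes, and likewise for $\MGL_c$.
\end{thmintro}

\begin{remintro}
Affineness is needed: $[\PP^1,\MGL_1]=\operatorname{Pic}(\PP^1)$ contains classes that are not effective. So is the hypothesis $c\geq 1$. For $c=0$ the statement would say that the singular construction of every smooth variety is $\A^1$-local, which is false \cite{BHS}. We do not treat finite fields.
\end{remintro}

\subsection*{Applications}
Thom's first use of his theorem was to decide which cohomology classes are carried by submanifolds. Borel and Haefliger \cite{BH} raised the corresponding question for algebraic cycles, and Hartshorne, Rees and Thomas \cite{HRT} showed that there are obstructions. Koll\'ar and Voisin \cite{KV}, extending work of Hironaka, proved that in characteristic $0$ every codimension $c$ cycle on a smooth projective variety of dimension $<2c$ is rationally equivalent to a linear combination of smooth subvarieties. Benoist \cite[Theorem 4.7]{Ben} showed that this fails in dimension $2c$ for most $c$. On affine varieties we obtain a necessary and sufficient condition in all dimensions, and the middle dimension is unobstructed.

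\begin{thmintro}[See Theorems~\ref{thm:criterion} and \ref{thm:middle}]\label{intro:smoothing}
Assume $k$ is infinite, $X$ is a smooth affine $k$-scheme and $c\geq1$.
\begin{enumerate}
\item A class in $CH^c(X)$ is the class of a smooth closed subscheme if and only if it is the pullback of the Thom class along a motivic map $X\to\MGL_c$.
\item If $k$ is algebraically closed of characteristic $0$ and $\dim X\le 2c$, then every class in $CH^c(X)$ is the class of a smooth closed subscheme.
\end{enumerate}
\end{thmintro}

Combining Theorem~\ref{intro:main} with \cite{ABH} gives a model for all the groups $\MGL^{p,q}$ in the style of Bloch's higher Chow groups; the question of finding one is recorded in \cite{LD}.

\begin{thmintro}[See Theorem~\ref{thm:stable}]\label{intro:stable}
Assume $k$ has characteristic $0$ and $X$ is smooth and affine. If $c\ge2$ and $\dim X+n\le 2c-2$, then $\pi_n\Sub^c(X)\cong\MGL^{2c-n,c}(X)$. For arbitrary $c\in\Z$ and $n\ge0$,
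\[
\MGL^{2c-n,c}(X)\cong\pi_n\Sub^{c+m}(X\times Q_{2m})\qquad\text{for all }m\gg0.
\]
\end{thmintro}

Thus, for $\dim X\le2c-2$, the Levine--Morel group $\Omega^c(X)$ is the set of smooth subvarieties modulo smooth families over $\A^1$. Neither formal sums nor the double point relations of \cite{LP} are needed. That smooth subvarieties generate $\Omega^c$ below the middle dimension was proved for projective varieties by Huang \cite{Hua}.

Two further consequences can be stated without homotopy theory. In characteristic $0$, every local complete intersection in a smooth affine variety has an embedded smoothing over $\A^1$ (Proposition~\ref{prop:lci}). Over any infinite field, every smooth closed subvariety of $\A^n$ is a retract of a smooth hypersurface in $\A^{n+1}$ (Corollary~\ref{cor:retract}).

\subsection*{Overview of the proof}
First, we write $\Th(E)$ as a colimit of explicit smooth affine varieties $Y_N$. Each contains a smooth subvariety $D_N$ that plays the role of the zero section, and $Y_N\setminus D_N$ is an affine bundle over a large open subset of an affine space. Every $E$-subvariety of an affine scheme is a preimage of some $D_N$, in an essentially unique way. This is the content of Section~\ref{s:models}.

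Second, we deform maps into $Y_N$. Although $B$ may contain no rational curve, $Y_N$ is covered by polynomial images of affine spaces. These give sprays in the sense of Gromov \cite{Gro}, and we construct them with enough smoothness to obtain a transversality theorem (Proposition~\ref{prop:transversality}). The passage from a generic parametrization to parametrizations near every point is a variant of an argument of Banecki \cite{Ban}. The way denominators are cleared goes back to Quillen \cite{Qui} and Lindel \cite{Lin}.

Third, we prove a homotopy extension theorem for maps into $Y_N$, and deduce that every motivic map from a smooth affine scheme to $Y_N$ comes from a morphism. The key point is to lift an affine line in $Y_N$ from a residue field to a discrete valuation ring that is not henselian (Proposition~\ref{prop:lines}). A lift exists on an \'etale neighborhood. We translate it so that its conjugates on the other sheets move off to infinity, and then glue their polar parts.

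The Freudenthal theorem is not used in the proof of Theorem~\ref{intro:main}; it enters only in Section~\ref{s:applications}.

\subsection*{Notation and conventions}
Throughout, $k$ is an infinite field and $c\geq 1$. Smooth schemes are separated and of finite type over $k$. We write $\Map$ for the mapping space of unpointed motivic spaces and $[-,-]$ for its set of components. A \emph{homotopy} of morphisms is a morphism with source $S\times\A^1$. For $a\in\OO(S)$ we write $S_a$ for the locus where $a$ is invertible. An affine target is always embedded in an affine space, so that morphisms into it are tuples of functions, and congruences are read coordinatewise.

If $D\subset Y$ is a smooth closed subscheme of a smooth scheme and $S$ is smooth, then $h:S\to Y$ is \emph{transverse} to $D$ at $x$ if $h(x)\notin D$ or if $d_xh$ surjects onto the normal space of $D$.

\section{Preliminaries}
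In this section, we recall the two facts from motivic homotopy theory that enter the main theorem. We then record two ways of removing poles from a map to an affine scheme.

\subsection{Purity and the singular construction}

\begin{entry}[The collapse map]\label{par:purity}
If $W\subset X$ is a closed immersion of smooth schemes, there is a purity equivalence $X/(X\setminus W)\simeq\Th(N_{W/X})$. It is functorial for transverse morphisms of pairs \cite[\S3 Theorem 2.23]{MV}, \cite[Theorem 3.23]{Hoy2}. An $E$-subvariety therefore has a class
\[
\PT(W):\ X\longrightarrow X/(X\setminus W)\simeq\Th(N_{W/X})\longrightarrow\Th(E).
\]
\end{entry}

For a smooth scheme $Y$, let $\Sing Y(X)$ be the simplicial set $\Hom(X\times\Delta^\bullet,Y)$.

\begin{theorem}[Asok--Hoyois--Wendt {\cite[\S2]{AHW1}, \cite[Proposition 2.1.3]{AHW2}}]\label{thm:AHW}
Suppose that
\[
\Sing Y(X)\longrightarrow \Sing Y(X_a)\times^h_{\Sing Y(X'_a)}\Sing Y(X')
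\]
is a weak equivalence whenever $X'\to X$ is an \'etale morphism of smooth affine schemes and $a\in\OO(X)$ satisfies $\OO(X)/a\cong\OO(X')/a$. Then $\Sing Y(X)\to\Map(X,Y)$ is a weak equivalence for every smooth affine $X$.
\end{theorem}

\subsection{Clearing denominators}
In this subsection, $Y$ is an affine $k$-scheme of finite type.

\begin{lem}[Dilation; cf. \cite{Qui}]\label{lem:dilation}
Let $S$ be a reduced affine $k$-scheme, $a\in\OO(S)$ and $f:S\to Y$. Suppose $G:S_a\times\A^j\to Y$ satisfies $G(x,0)=f(x)$. For $M\gg0$, the morphism $G(x,a^Mv)$ extends to a morphism $G^{[M]}:S\times\A^j\to Y$ congruent to $f$ modulo $a^2(v_1,\dots,v_j)$.
\end{lem}

\begin{proof}
Write $G=f+\sum_{|\beta|\ge1}a^{-m}g_\beta v^\beta$ with $g_\beta$ regular on $S$. For $M\ge m+2$ set $G^{[M]}=f+\sum a^{M|\beta|-m}g_\beta v^\beta$. This map takes values in $Y$ both over $S_a$ and over $V(a)$, and $S$ is reduced.
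\end{proof}

\begin{entry}[Gabber's lemma]\label{par:gabber}
We use the presentation theorem \cite[Theorem 3.1.1]{CHK} in the following local form. Let $C$ be a local ring of a smooth $k$-scheme and $a$ a nonzero element of its maximal ideal. Then there are a local ring $\Lambda$ of an affine space over $k$, a local $k$-homomorphism $\Lambda\to C$ and $q\in\Lambda$ such that
\[
\sqrt{qC}=\sqrt{aC}\qquad\text{and}\qquad\Lambda/q^M\cong C/q^M\ \text{ for all }M.
\]
Indeed, the cited theorem exhibits a neighborhood of the point as an \'etale neighborhood of a hypersurface $V(q)\cong V(a)_{\rm red}$ in an open subset of affine space.
\end{entry}

Let $W\subset\A^n$ be a smooth closed subscheme and $H:W\times\A^j\to Y$ a morphism. We say that $H$ \emph{extends at} $w\in W$ if there are an open neighborhood $U\subset\A^n$ of $w$ and a morphism $U\times\A^j\to Y$ that agrees with $H$ on $(U\cap W)\times\A^j$. For $j=0$, the next result is essentially due to Banecki \cite[Proposition 3.1]{Ban}.

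\begin{proposition}\label{prop:generic}
If $H$ extends at the generic points of $W$, then it extends at every point of $W$.
\end{proposition}

\begin{proof}
We may assume $W$ is connected. Let $\Phi:\A^n_a\times\A^j\to Y$ extend $H$, where $a|_W\neq0$, and let $w\in W$ satisfy $a(w)=0$. Write $\Phi=\tilde H+a^{-m}G$, where $\tilde H$ is a polynomial lift of $H$ and $G$ is a tuple of polynomials vanishing on $W\times\A^j$.

Set $R=\OO_{\A^n,w}$ and $C=\OO_{W,w}$, and take $\Lambda$ and $q$ as in Paragraph~\ref{par:gabber}. Since $\Lambda$ is a localization of a polynomial ring, $\Lambda\to C$ lifts to $R$, which we thus regard as a $\Lambda$-algebra. Choose $l$ with $q^l\in aC$, and choose $M>l(m+1)$. Let $\bar x\in C^n$ be the coordinates. Write $\bar x=\gamma+q^M\bar b$ with $\gamma\in\Lambda^n$ and $b\in R^n$, and put $\sigma=\gamma+q^Mb\in R^n$.

Then $\sigma$ lifts $\bar x$. Modulo $q^M$ it is the image of $\bar x$ under $C\to C/q^M\cong\Lambda/q^M\to R/q^M$. Hence $G(\sigma,t)\equiv0$ modulo $q^M$, and $q^l\in(a(\sigma),q^M)$. As $q$ lies in the maximal ideal, $a(\sigma)$ divides $q^l$. Therefore $\Phi(\sigma,t)$ has coordinates in $R[t]$. Since $R$ and $C$ are domains and $a\neq0$ in $C$, it lies in $Y(R[t])$ and reduces to $H$ in $Y(C[t])$.
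\end{proof}

\section{Smooth models of Thom spaces}\label{s:models}
In this section, we construct the models of $\Th(E)$ and show that they classify subschemes with normal bundle induced from $E$.

\subsection{The construction}
The only property of the models needed in Section~\ref{s:deformation} is the following one.

\begin{defn}
A \emph{parametrized pair} $(Y,D)$ consists of a connected smooth affine scheme $Y$ and a smooth closed subscheme $D$ of pure codimension $c$, such that some morphism $\phi:\A^L\to Y\setminus D$ has a section over a nonempty open subset.
\end{defn}

\begin{lem}\label{lem:embedding}
There are a smooth closed subscheme $Z\subset\A^m$ and a composite $Z\to B$ of torsors under vector bundles such that $N_{Z/\A^m}\cong E|_Z\oplus\OO^r$ for some $r$.
\end{lem}

\begin{proof}
By the Jouanolou--Thomason device \cite[Proposition 4.4]{Wei}, we may assume $B$ is affine. Choose $F$ with $F\oplus T_B\oplus E\cong\OO^s$ and let $Z$ be the total space of $F$, so that $T_Z\oplus E\cong\OO^s$. For any closed embedding $Z\subset\A^r$ we get $N_{Z/\A^r}\oplus\OO^s\cong E\oplus\OO^r$. Take $Z\subset\A^r\subset\A^{r+s}$.
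\end{proof}

\begin{construction}\label{cons:model}
For $N\geq 2$ let $V_N=\A^m\times\A^N$, with coordinates $w_1,\dots,w_N$ on the second factor. Let $J$ be the ideal of $Z=Z\times0$ in $V_N$. Choose equations of $Z$ in $\A^m$ that generate its ideal. Choose also $r$ equations that lift a basis of the summand $\OO^r$ of its conormal bundle. Append $w_1,\dots,w_N$ to both lists, and call the resulting lists $(f_j)$ and $(g_i)$. Thus the $f_j$ generate $J$, and the $g_i$ form a basis of a summand of $J/J^2$ with quotient $E^\vee|_Z$.

Let $\mathbb M$ be the affine space with coordinates $\mu_{ijl}$. Define
\[
Y_N:=\Big\{\,g_i=\sum_{j,l}\mu_{ijl}f_jf_l\ \text{ for all }i\,\Big\}\subset V_N\times\mathbb M,\qquad D_N:=Z\times\mathbb M.
\]
The ideal of $D_N$ in $Y_N$ is generated by the $f_j$. Setting the new coordinates equal to $0$ gives closed immersions $Y_N\subset Y_{N+1}$ under which $D_{N+1}$ pulls back to $D_N$. We put $Y_\infty=\colim_NY_N$.
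\end{construction}

\begin{proposition}\label{prop:model}
Each $(Y_N,D_N)$ is a parametrized pair, and $D_N$ is an $E$-subvariety of $Y_N$, compatibly in $N$. The classes $\PT(D_N)$ induce a motivic equivalence $Y_\infty\simeq\Th(E)$.
\end{proposition}

\begin{proof}
Along $D_N$, the differentials of the defining equations are the $dg_i$. Hence $Y_N$ is smooth along $D_N$, and $D_N$ has codimension $c$ and conormal bundle $E^\vee$. Over $V_N\setminus Z$, the equations are affine linear in $\mu$ with surjective linear part. So $Y_N\setminus D_N\to V_N\setminus Z$ is a torsor under a vector bundle. Since $c\ge1$, it follows that $Y_N$ is smooth and connected.

Let $\phi_0$ be the endomorphism of $V_N$ that replaces $w_2$ by $1+w_1w_2$. It is birational and its image misses $Z$. Since $V_N$ is affine, the pullback of the torsor along $\phi_0$ is a vector bundle, and so a retract of a trivial bundle. The total space of that trivial bundle is an affine space, and its map to $Y_N\setminus D_N$ has a section over $w_1\ne0$.

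The inclusion $V_N\setminus Z\to V_{N+1}\setminus Z$ is homotopic, through $v\mapsto(v,t)$, to a map into the contractible subscheme $V_N\times1$. Hence $\colim_N(Y_N\setminus D_N)$ is contractible. By purity,
\[
Y_\infty\simeq\colim_NY_N/(Y_N\setminus D_N)\simeq\colim_N\Th(E|_{D_N})\simeq\Th(E).\qedhere
\]
\end{proof}

\subsection{The universal property}
A morphism $h:S\to Y_N$ \emph{induces} a triple: the closed subscheme $W=h^{-1}(D_N)$ with ideal $I$, a morphism $\varphi:W\to B$, and a surjection $\tau:\varphi^*E^\vee\to I/I^2$.

\begin{proposition}\label{prop:universal}
Let $S$ be an affine $k$-scheme of finite type. Let $W$ and $S_0$ be closed subschemes with ideals $I$ and $K$, and assume $\Tor_1(\OO_S/I,\OO_S/K)=0$. Let $\varphi:W\to B$ be a morphism and $\tau:\varphi^*E^\vee\to I/I^2$ an isomorphism. Suppose $h_0:S_0\to Y_N$ induces the restriction of $(W,\varphi,\tau)$ to $S_0$. Then, after increasing $N$, $h_0$ extends to a morphism $S\to Y_N$ inducing $(W,\varphi,\tau)$.
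\end{proposition}

\begin{proof}
Since $I/I^2$ is projective over $\OO_S/I$, the hypothesis gives $I\cap K=IK$ and $I^2\cap K=I^2K$. Write $h_0=(p_0,\mu_0)$ with $p_0:S_0\to V_N$. As $W$ is affine, $\varphi$ lifts to a morphism $z:W\to Z$ that agrees with $p_0$ on $W\cap S_0$. Choose $p:S\to V_N$ extending $z$ and $p_0$.

We first correct $p$ to first order along $W$. Let $\theta:z^*(J/J^2)\to I/I^2$ be the map induced by $p$. Let $\theta'$ be the projection to $\varphi^*E^\vee$ followed by $\tau$. The two agree on $S_0$, so $\theta'-\theta$ takes values in $K\cdot I/I^2$. Since $Z$ is smooth, $J/J^2$ is a summand of $\Omega_{V_N}|_Z$. Extend $\theta'-\theta$ by zero on a complement, and lift the images of the coordinate differentials to a vector $u$ with entries in $KI$. After replacing $p$ by $p+u$, we have $\theta=\theta'$. In particular $g_i(p)\in I^2$, and the ideal $I'=(f_j(p))$ satisfies $I'+I^2=I$.

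The hypothesis on $h_0$ gives $I=I'+KI$, and therefore $I=I'+KI^2$. Increase $N$, and use generators of $KI^2$ as the new coordinates of $p$. Now $(f_j(p))=I$, and still $g_i(p)\in I^2$ for all $i$.

Finally, lift $\mu_0$ arbitrarily to $S$. The errors $g_i(p)-\sum\mu_{ijl}f_j(p)f_l(p)$ lie in $I^2\cap K=KI^2$. They can therefore be removed by adding elements of $K$ to the $\mu_{ijl}$.
\end{proof}

\section{Deforming maps to parametrized pairs}\label{s:deformation}
In this section, we fix a parametrized pair $(Y,D)$ with $Y\subset\A^n$. We prove a transversality theorem, a homotopy extension theorem and Nisnevich excision for morphisms into $Y$. If $\psi:\A^L\to Y$ is given by polynomials of degree $\le e$, we write $\hat\psi(P,q)=q^e\psi(P/q)$ for its homogenization.

\subsection{Charts, sprays and transversality}

\begin{proposition}\label{prop:charts}
For each $y\in Y$ there is a morphism $\psi:\A^{n+1}\to Y$ that is smooth at every point of $\psi^{-1}(D)$ and has a section over a neighborhood of $y$.
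\end{proposition}

\begin{proof}
We may assume $y$ is closed. Let $\rho$ be a rational section of $\phi:\A^L\to Y\setminus D$. Lifting the coordinates of $\rho$ to $\A^n$ and composing with $\phi$ shows that $\mathrm{id}_Y$ extends at the generic point. By Proposition~\ref{prop:generic}, there is $r:\A^n_b\to Y$, with $b(y)\ne0$, that is the identity on $Y_b$. After shrinking, $r$ is smooth.

Write $\rho r=P/Q$, where $Q$ is a product of irreducible polynomials vanishing at $y$ and $P$ is regular at $y$. Shrink again so that $P$ is regular on $\A^n_b$. The polynomials $b$ and $Q$ are coprime, so $V(b,Q)$ has codimension at least $2$. Fix a geometric point $\bar y$ over $y$. Since $k$ is infinite, there is $x_0\in k^n$ such that $b(x_0)Q(x_0)\neq0$, the line through $x_0$ and $\bar y$ misses $V(b,Q)$, and the leading form of $Q$ does not vanish at $\bar y-x_0$.

Let $R=\OO_{\A^n,y}$, with coordinates $x$. Put $\ell=x_0+t(x-x_0)$ and $q=Q(\ell)\in R[t]$, and let $e\geq\deg\phi$. The leading coefficient of $q$ is a unit, so $R[t]/q^{e+2}t(t-1)$ is finite over $R$. The element $b(\ell)$ is invertible on the closed fiber of this algebra, and hence in the algebra itself. So $P(\ell)$ is congruent modulo $q^{e+2}t(t-1)$ to some $\tilde P\in R[t]^L$. Then
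\[
\hat\phi(\tilde P,q)\equiv\hat\phi(P(\ell),q)=q^e\,r(\ell)\pmod{q^{e+2}t(t-1)}.
\]
It follows that $\gamma:=\phi(\tilde P/q)$ lies in $Y(R[t])$ and that $\gamma\equiv r(\ell)$ modulo $q^2t(t-1)$.

Spread these statements out to $\gamma:\A^n_a\times\A^1\to Y$, with $a(y)\neq0$. We have $\gamma(x,0)=r(x_0)$ and $\gamma(x,1)=r(x)$. Since $\phi$ misses $D$, we also have $\gamma^{-1}(D)\subset V(q)$ and $r(x_0)\notin D$. On $V(q)$ the coordinate $t$ does not vanish, so $r\circ\ell$ is smooth there. The same holds for $\gamma$, which agrees with $r\circ\ell$ to first order along $V(q)$. Take $\psi=\gamma^{[M]}$ as in Lemma~\ref{lem:dilation}. It equals $r(x_0)$ over $V(a)$, and $y'\mapsto(y',a(y')^{-M})$ is a section over $Y_a$.
\end{proof}

\begin{entry}[Sprays]\label{par:sprays}
Choose a cover $Y=Y_{a_1}\cup\dots\cup Y_{a_l}$ and morphisms $\psi_i$ as in Proposition~\ref{prop:charts}, with sections $\rho_i$ over $Y_{a_i}$. By Lemma~\ref{lem:dilation}, for $\kappa\gg0$ the formula
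\[
s_i(y,v)=\psi_i\big(\rho_i(y)+a_i(y)^\kappa v\big)
\]
defines a morphism $s_i:Y\times\A^{n+1}\to Y$ with $s_i(y,v)\equiv y$ modulo $a_i^2\cdot(v)$. Let
\[
s(y,v_1,\dots,v_l)=s_l(\cdots s_2(s_1(y,v_1),v_2)\cdots,v_l).
\]
\end{entry}

\begin{proposition}[Transversality]\label{prop:transversality}
Let $S$ be smooth and affine, $C\subset S$ a closed subscheme and $h:S\to Y$ a morphism. There is a homotopy, constant on $C$, from $h$ to a morphism that agrees with $h$ to first order along $C$ and is transverse to $D$ outside $C$.
\end{proposition}

\begin{proof}
We may assume $S$ has pure dimension $d$. Embed $S$ in an affine space and let $\delta_1,\delta_2,\dots$ generate the ideal of $C$. Fix $i$ and $j$. For an affine linear map $\lambda:S\to\A^{n+1}$, put $h'=s_i(h,\delta_j^2\lambda)$. Where $a_i(h)\delta_j$ vanishes, $h'$ has the same $1$-jet as $h$. On the complement $U$ we have $h'=\psi_i\circ g_\lambda$, where
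\[
g_\lambda=\rho_i(h)+a_i(h)^\kappa\delta_j^2\lambda .
\]
As $\psi_i$ is smooth along $D'=\psi_i^{-1}(D)$, the map $h'$ is transverse to $D$ on $U$ if $g_\lambda$ is transverse to $D'$.

At each geometric point of $U$, the $1$-jet of $g_\lambda$ is a surjective affine function of $\lambda$. The jets that are not transverse to $D'$ have codimension $c+\max(d-c+1,0)>d$. Hence $h'$ is transverse on $U$ for general $\lambda$, and such a $\lambda$ exists over $k$.

Perform this replacement once for each pair $(i,j)$. If the final map is not transverse at $x$, then no step changed the $1$-jet at $x$, and $a_i(h(x))\delta_j(x)=0$ for all $i,j$. Thus $x\in C$. Multiplying all the chosen $\lambda$ by $t$ gives the homotopy.
\end{proof}

\subsection{Ambient homotopies}
We next show that the spray $s$ joins nearby points without passing to an \'etale neighborhood.

\begin{lem}\label{lem:splitting}
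Let $R$ be a $k$-algebra and $I$ an ideal contained in its Jacobson radical. If $y,y'\in Y(R)$ are congruent modulo $I$, then $y'=s(y,v)$ for a vector $v$ with entries in $I$.
\end{lem}

\begin{proof}
Choose $m\geq1$ so that every $a_i^m\rho_i$ is regular on $Y$, and let $M=2m+\kappa$. Fix $i$ and write $a=a_i$. We claim that, for any such $R$ and $I$,
\begin{equation}\tag{$*$}
y\equiv y'\bmod a(y')^MI\quad\Longrightarrow\quad y'=s_i(y,v)\text{ for some $v$ with entries in $I$.}
\end{equation}
Suppose first that $R$ is a domain and $a(y')\ne0$. Then $a(y)$ is a unit multiple of $a(y')$, and $\rho_i(y')-\rho_i(y)$ has entries in $a(y')^{M-2m}I$. So $v=(\rho_i(y')-\rho_i(y))/a(y)^\kappa$ works.

We reduce to this case using a universal example. Choose a section $\nu$ of $\mathrm{pr}_2^*T_Y$ on $Y\times Y$ that vanishes on the diagonal and whose derivative there along the first factor is the identity. Let
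\[
\Gamma=\{(y,y',\eta)\in Y\times TY:\ \nu(y,y')=a(y')^M\eta\}.
\]
Let $I_0$ be the ideal of the copy of $Y$ given by $y=y'$, $\eta=0$, and let $R_0$ be the localization of $\OO(\Gamma)$ at $1+I_0$. The projection $\Gamma\to TY$ is \'etale along this copy of $Y$. So $R_0$ is regular with connected spectrum, hence a domain, and $a(y')\ne0$ in $R_0$. By Nakayama's lemma, $\nu$ and $y-y'$ generate the same ideal of $R_0$. Thus the hypothesis of $(*)$ holds for $(R_0,I_0)$, and so does its conclusion. Given arbitrary $(R,I,y,y')$ as in $(*)$, we can write $\nu(y,y')=a(y')^M\eta$ with $\eta\in I\cdot y'^*T_Y$. This defines a homomorphism $R_0\to R$ carrying $I_0$ into $I$, and $(*)$ follows.

Now put $I_i=(a_{i+1}(y')^M,\dots,a_l(y')^M)I$ for $1\le i\le l$, so that $I_l=0$. Since the $a_i$ generate the unit ideal, we may apply $(*)$ successively in the rings $R/I_1,\dots,R/I_l$. Starting from $y_0=y$, this gives vectors $v_i$ with entries in $I$ such that $y_i:=s_i(y_{i-1},v_i)$ is congruent to $y'$ modulo $I_i$. Then $y_l=y'$.
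\end{proof}

\begin{proposition}\label{prop:ambient}
Let $S$ be smooth and affine and $H:S\times\A^1\to Y$ a homotopy. There is a morphism $\epsilon:S\times\A^1\times Y\to Y$ such that
\[
\epsilon(x,0,y)=y,\qquad\epsilon(x,t,H(x,0))=H(x,t).
\]
\end{proposition}

\begin{proof}
Apply Lemma~\ref{lem:splitting} to the localization of $\OO(Y\times Y)$ at the functions equal to $1$ on the diagonal. We obtain such a function $b$ and a tuple $v$ of functions on $(Y\times Y)_b$ with $v(y,y)=0$ and $s(y,v(y,y'))=y'$. On the open subset of $S\times Y$ where $b(H(x,0),y)$ is invertible, the formula
\[
G(x,t,y)=s\big(H(x,t),\,v(H(x,0),y)\big)
\]
defines a homotopy that starts at the projection to $Y$. Take $\epsilon=G^{[M]}$. At $y=H(x,0)$ we have $b=1$ and $v=0$, which gives the second identity.
\end{proof}

\subsection{Lifting affine lines}

\begin{proposition}\label{prop:lines}
If $W$ is a smooth closed subscheme of an affine space, then every homotopy $H:W\times\A^1\to Y$ extends at every point of $W$.
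\end{proposition}

\begin{proof}
By Proposition~\ref{prop:generic}, it suffices to treat a generic point of $W$. Let $F$ be its residue field.

\noindent{\bf Step 1.} (Reduction to a discrete valuation ring) Since $W$ is smooth, $F=F_0(\alpha)$, where $F_0/k$ is purely transcendental and $\alpha$ has a separable minimal polynomial $p\in F_0[z]$. The ring $A=F_0[z]_{(p)}$ is a localization of a polynomial ring over $k$. So $A\to F$ lifts to the local ring of the ambient affine space, and it suffices to lift $H\in Y(F[t])$ to $Y(A[t])$. This is clear if $F=F_0$, so assume $\deg p\ge2$. By Proposition~\ref{prop:charts}, we can write $H=\psi(P/q)$, where $\psi:\A^{n+1}\to Y$ has degree $\le e$, $P\in F[t]^{n+1}$ and $q\in F[t]$ is monic.

\noindent{\bf Step 2.} (Moving the conjugates to infinity) Let $A'=F[z]_{(z-\alpha)}$. Both $A$ and $A'$ have uniformizer $p$ and residue field $F$, and $A=A'\cap F_0(z)$. For each $F_0$-embedding $\sigma:F\to\bar F$, put
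\[
\theta_\sigma=\frac{(z-\sigma\alpha)^2}{p(z)},\qquad q_\sigma=(\sigma q)(t+\theta_\sigma).
\]
Write $\theta$ and $q_1$ when $\sigma$ is the inclusion. Then $\theta\in pA'$ and $q_1\in A'[t]$. The difference of two distinct $\theta_\sigma$ is a nonzero polynomial of degree $\le1$ divided by $p$, so it is not constant. Therefore the $q_\sigma$ are pairwise coprime in $\bar F(z)[t]$. Set
\[
q_2=\prod_{\sigma\ne1}p^{\deg q}q_\sigma,\qquad Q=q_1q_2\in F_0(z)[t].
\]
Each factor of $q_2$ is a polynomial in $z$ and $t$ whose value at $z=\alpha$ is the nonzero constant $(\alpha-\sigma\alpha)^{2\deg q}$. Hence $q_2\in A'[t]$ reduces to a nonzero constant modulo $p$, and $Q\in A[t]$.

We claim that
\begin{equation}\tag{$**$}
A[t]/Q^e\longrightarrow A'[t]/q_1^e
\end{equation}
is an isomorphism. Modulo $p$, it is the identity of $F[t]/q^e$. After inverting $p$ and extending scalars from $F_0(z)$ to $\bar F(z)$, it is the Chinese remainder isomorphism for the $q_\sigma^e$. Both sides are free of $p$-torsion. So $(**)$ is injective, and its cokernel is a $p$-power torsion module on which $p$ is injective. The claim follows.

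\noindent{\bf Step 3.} (Gluing) By $(**)$, there is $\tilde P\in A[t]^{n+1}$ congruent to $q_2P(t+\theta)$ modulo $q_1^e$. Since $q_2$ is a unit modulo $p$, we may change $\tilde P$ by a multiple of $Q^e$ so that the congruence holds modulo $pq_1^e$. Then, in $A'[t]$,
\[
\hat\psi(\tilde P,Q)\equiv\hat\psi\big(q_2P(t+\theta),q_2q_1\big)=Q^eH(t+\theta)\pmod{pq_1^e}.
\]
By $(**)$ again, $Q^e$ divides $\hat\psi(\tilde P,Q)$ in $A[t]$. Thus $\psi(\tilde P/Q)\in Y(A[t])$. Reducing the congruence modulo $p$ shows that it lifts $H$.
\end{proof}

\subsection{Homotopy extension and excision}

\begin{proposition}\label{prop:kan}
If $X$ is smooth and affine and $X_0\subset X$ is a smooth closed subscheme, then $\Sing Y(X)\to\Sing Y(X_0)$ is a Kan fibration. In particular, $\Sing Y(X)$ is a Kan complex.
\end{proposition}

\begin{proof}
Let $j\geq1$. We are given compatible morphisms $f$ to $Y$ on the subschemes $X\times\{t_i=0\}$, $1\le i\le j$, and $X_0\times\A^j$ of $X\times\A^j$. We must extend them to $X\times\A^j$.

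Suppose $j=1$, and write $H$ for the given homotopy on $X_0$. By Proposition~\ref{prop:lines}, there are $b_1,\dots,b_l\in\OO(X)$ with no common zero on $X_0$, and homotopies $H_i$ on $X_{b_i}$ extending $H$. Apply Proposition~\ref{prop:ambient} to $H_i(x,t+u)$, viewed as a homotopy in $u$ over $X_{b_i}\times\A^1$, and then apply Lemma~\ref{lem:dilation}. We obtain $M$ and morphisms $\epsilon_i:X\times\A^2\times Y\to Y$ such that $\epsilon_i(x,t,0,y)=y$ and
\[
\epsilon_i\big(x,t,u,H(x,t)\big)=H(x,t+b_i^Mu)\qquad\text{for }x\in X_0.
\]
Choose $\beta_i\in\OO(X)$ with $\sum\beta_ib_i^M=1$ on $X_0$, and put $\chi_i=\sum_{i'\le i}\beta_{i'}b_{i'}^M$. Define
\[
F_0(x,t)=f(x,0),\qquad F_i(x,t)=\epsilon_i\big(x,\chi_{i-1}t,\beta_it,F_{i-1}(x,t)\big).
\]
By induction, $F_i(x,0)=f(x,0)$ on $X$ and $F_i(x,t)=H(x,\chi_it)$ on $X_0$. So $F_l$ is the required extension.

Suppose $j>1$, and write $t=(t',t_j)$. The induction hypothesis for the pair $(X\times\A^1,X_0\times\A^1)$ gives $G:X\times\A^j\to Y$ that agrees with $f$ on all the given subschemes except perhaps $X\times\{t_j=0\}$. Let $\epsilon$ be given by Proposition~\ref{prop:ambient} for $G$, viewed as a homotopy in $t_j$. Then
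\[
F(x,t',t_j)=\epsilon\big(x,t',t_j,f(x,t',0)\big)
\]
equals $f$ for $t_j=0$. On the other given subschemes $f(x,t',0)=G(x,t',0)$, so $F=G=f$ there.
\end{proof}

\begin{proposition}\label{prop:naive}
For every smooth affine $X$, the map $\Sing Y(X)\to\Map(X,Y)$ is a weak equivalence.
\end{proposition}

\begin{proof}
Write $\mathscr F=\Sing Y$, and let $X'\to X$ and $a$ be as in Theorem~\ref{thm:AHW}. We may assume $X$ is connected and $a\ne0$. Choose a closed embedding $X'\subset X''=X\times\A^j$ over $X$. By Proposition~\ref{prop:kan} and the $\A^1$-invariance of $\mathscr F$, it suffices to show that the inclusion
\[
\mathscr F(X'')\subset\mathscr P:=\mathscr F(X''_a)\times_{\mathscr F(X'_a)}\mathscr F(X')
\]
is a weak equivalence. An $i$-simplex of $\mathscr P$ has the form $G_0+a^{-m}G_1$, where $G_0$ and $G_1$ are regular on $X''\times\Delta^i$ and $G_1$ vanishes on $X'\times\Delta^i$.

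Let $z$ be the coordinates on $\A^j$. For each $M$ we have $\OO(X)/a^M\cong\OO(X')/a^M$. So there are $\gamma\in\OO(X)^j$ and $b\in\OO(X'')^j$ with $z=\gamma+a^Mb$ on $X'$. Define an endomorphism of $X''$ by $\sigma(x,z)=(x,\gamma+a^Mb)$. It is the identity on $X'$, and modulo $a^M$ it factors through $X'$. If $M\ge m$, then $\sigma^*(G_0+a^{-m}G_1)$ is therefore regular on $X''\times\Delta^i$.

The linear homotopy from the identity to $\sigma$ lies over $X$ and is constant on $X'$. It induces a simplicial homotopy of self-maps of the pair $(\mathscr P,\mathscr F(X''))$. For $M$ large, this homotopy carries any given finite subcomplex of $\mathscr P$ into $\mathscr F(X'')$. The inclusion is therefore a weak equivalence.
\end{proof}

\section{The Pontryagin--Thom theorem}
In this section, we assemble the proof of Theorem~\ref{intro:main} and draw a first consequence of its relative form.

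\subsection{The main result}

\begin{theorem}\label{thm:main}
Assume $k$ is an infinite field, $X$ is a smooth affine $k$-scheme and $E$ is a vector bundle of rank $c\ge1$ on a smooth $k$-scheme $B$.
\begin{enumerate}
\item There is a weak equivalence $\Sub(X;E)\simeq\Map(X,\Th(E))$ that takes a vertex $W$ to $\PT(W)$. It is natural in $(B,E)$ up to homotopy.
\item Let $X_0\subset X$ be a smooth closed subscheme and $W_0$ an $E$-subvariety of $X_0$. If $\xi\in[X,\Th(E)]$ restricts to $\PT(W_0)$, then $\xi=\PT(W)$ for an $E$-subvariety $W$ that meets $X_0$ transversally in $W_0$.
\item Two $E$-subvarieties of $X$ are cobordant if and only if they have the same class in $[X,\Th(E)]$.
\end{enumerate}
The same statements hold for $\Sub^c(X)$ and $\MGL_c$.
\end{theorem}

\begin{proof}
Let $\mathscr T_N\subset\Sing Y_N(X)$ consist of the morphisms $X\times\Delta^n\to Y_N$ that are transverse to $D_N$ and remain so on every face. Put $\mathscr T_\infty=\bigcup_N\mathscr T_N$. Taking preimages of $D_N$ gives the first map in the diagram
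\[
\Sub(X;E)\longleftarrow\mathscr T_\infty\longrightarrow\colim_N\Sing Y_N(X)\longrightarrow\Map(X,\Th(E)).
\]

\noindent{\bf Step 1.} (The first map is a trivial fibration) Let $(W,\varphi,\tau)$ be an $n$-simplex of $\Sub(X;E)$ whose boundary is lifted to $\mathscr T_N$. Put $S=X\times\Delta^n$ and $S_0=X\times\partial\Delta^n$. The lifts on the facets glue to $h_0:S_0\to Y_N$. By transversality, $W_0=W\cap S_0$ is a reduced Cartier divisor in $W$. In particular, the $\Tor$ condition of Proposition~\ref{prop:universal} holds. Since $W_0$ is reduced, we may check on facets that $h_0$ maps $W_0$ into $D_N$ and induces $\varphi$ and $\tau$ there. Nakayama's lemma then gives $h_0^{-1}(D_N)=W_0$ as schemes. Proposition~\ref{prop:universal} extends $h_0$ to a morphism inducing $(W,\varphi,\tau)$, and such a morphism lies in $\mathscr T_\infty$.

\noindent{\bf Step 2.} (The second map is a weak equivalence) Apply Proposition~\ref{prop:transversality} with $C=X\times\partial\Delta^n$. It shows that a simplex of $\Sing Y_N(X)$ with boundary in $\mathscr T_N$ is homotopic, relative to its boundary, to a simplex of $\mathscr T_N$. Since $\Sing Y_N(X)$ is a Kan complex, induction over skeleta gives a deformation retraction onto $\mathscr T_N$.

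\noindent{\bf Step 3.} (The third map is a weak equivalence) This follows from Propositions~\ref{prop:naive} and \ref{prop:model}, because $X$ is a compact motivic space. By functoriality of purity, a transverse $h:X\to Y_N$ is sent to $\PT(h^{-1}(D_N))$.

\noindent{\bf Step 4.} (Naturality) Suppose $E$ is the pullback of $E'$ along $B\to B'$, and let $Y'_\infty$ be a model for $\Th(E')$. Each $D_N$ is an $E'$-subvariety of $Y_N$. Applying Proposition~\ref{prop:universal} successively to $Y_2$ and to the inclusions $Y_N\subset Y_{N+1}$, we obtain a map $Y_\infty\to Y'_\infty$ that induces these $E'$-subvarieties. It gives a map between the two diagrams above. This proves (1).

\noindent{\bf Step 5.} (The relative statement) Choose $h_0:X_0\to Y_N$ inducing $W_0$, and $h_1:X\to Y_N$ representing $\xi$. After increasing $N$, the vertices $h_0$ and $h_1|_{X_0}$ lie in the same component of $\Sing Y_N(X_0)$. By Proposition~\ref{prop:kan}, we may assume they are equal. Then $h_1$ is transverse to $D_N$ along $X_0$, and Proposition~\ref{prop:transversality} with $C=X_0$ proves (2). Statement (3) follows from (1), and from (2) for $X\times\{0,1\}\subset X\times\A^1$.

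\noindent{\bf Step 6.} (The universal bundle) Let $\gamma_j$ be the tautological subbundle on the Grassmannian $\mathrm{Gr}(c,j)$, so that $\MGL_c=\colim_j\Th(\gamma_j)$. A $\gamma_j$-subvariety is a smooth subscheme together with $j$ generators of its conormal bundle. Generators given over $X\times\partial\Delta^n$ extend to generators over $X\times\Delta^n$ after increasing $j$: lift them, and adjoin any generating set multiplied by the equation of $\partial\Delta^n$. Thus $\colim_j\Sub(X;\gamma_j)\to\Sub^c(X)$ is a trivial fibration. By Step 4 we may pass to the colimit in $j$.
\end{proof}

\subsection{Complements}

\begin{cor}\label{cor:retract}
Every smooth closed subscheme $B\subset\A^n$ is a retract of a smooth hypersurface in $\A^{n+1}$.
\end{cor}

\begin{proof}
Let $E$ be the trivial line bundle on $B$. Then $W_0=B\times0$ is an $E$-subvariety of $X_0=B\times\A^1\subset\A^{n+1}$, with $\varphi$ the identity. The class $\PT(W_0)$ is constant, because it is constant on $B\times1$, and so it extends to $\A^{n+1}$. By Theorem~\ref{thm:main}(2), $W_0$ extends to an $E$-subvariety $W\subset\A^{n+1}$. Its structure map $W\to B$ is the retraction.
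\end{proof}

\section{Applications}\label{s:applications}
In this section, we prove Theorems~\ref{intro:smoothing} and \ref{intro:stable}. Throughout, $X$ is a smooth affine $k$-scheme.

\subsection{Smoothing cycles and subschemes}
Call a class in $CH^c$ \emph{smooth} if it is the class of a smooth closed subscheme of pure codimension $c$. Let $u\in H^{2c,c}(\MGL_c,\Z)$ be the Thom class.

\begin{theorem}\label{thm:criterion}
A class $\alpha\in CH^c(X)$ is smooth if and only if $\alpha=\xi^*u$ for some $\xi\in[X,\MGL_c]$. Consequently, the following classes on $X$ are smooth:
\begin{enumerate}
\item pullbacks of smooth classes along arbitrary morphisms from $X$ to smooth schemes;
\item products of smooth classes;
\item classes of local complete intersection closed subschemes of pure codimension $c$.
\end{enumerate}
\end{theorem}

\begin{proof}
We have $\PT(W)^*u=[W]$, so the criterion follows from Theorem~\ref{thm:main}. Point (1) is then immediate. Point (2) holds because the maps $\MGL_c\wedge\MGL_{c'}\to\MGL_{c+c'}$ respect Thom classes. For (3), choose $j$ generators of the conormal bundle of the given subscheme $W$, and let $Y_N$ be a model for $\Th(\gamma_j)$. Proposition~\ref{prop:universal} gives $h:X\to Y_N$ with $h^{-1}(D_N)=W$ as schemes. Then $[W]=h^*[D_N]$, and (1) applies.
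\end{proof}

\begin{proposition}\label{prop:lci}
Assume $k$ has characteristic $0$, and let $W\subset X$ be a local complete intersection closed subscheme of pure codimension $c$. There is a closed subscheme of $X\times\A^1$, flat over $\A^1$, whose fiber over $0$ is $W$ and whose general fiber is smooth.
\end{proposition}

\begin{proof}
Take $h$ as in the preceding proof. Apply Proposition~\ref{prop:transversality} to the constant homotopy $X\times\A^1\to Y_N$, with $C=X\times0$. The preimage of $D_N$ under the resulting morphism has fiber $W$ over $0$ and is smooth elsewhere. It is locally defined by $c$ equations, so it is flat over $\A^1$ along $W$. An irreducible component contained in another fiber is a connected component, and we discard it. What remains is flat, and its general fiber is smooth by generic smoothness.
\end{proof}

\subsection{Algebraic cobordism}
From now on $k$ has characteristic $0$.

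\begin{entry}[The stable range]\label{par:freudenthal}
We use the Freudenthal theorem of \cite[\S6.3]{ABH} in the following form. If $j\ge2$ and $\mathscr X$ lies in the weak cellular class $O(S^{2j,j})$, then the fiber of $\mathscr X\to\Omega^\infty\Sigma^\infty\mathscr X$ lies in $O(S^{4j-1,2j})$, and so is $(2j-2)$-connected. The class $O(S^{2j,j})$ is closed under colimits and cofiber extensions, and contains all Thom spaces of rank $\geq j$ \cite[\S\S3.1, 3.3]{ABH}.

The cofiber of $\Sigma^{2,1}\MGL_j\to\MGL_{j+1}$ is the Thom space of two copies of the universal bundle of rank $j+1$. It follows that $\Sigma^\infty\MGL_c\to\Sigma^{2c,c}\MGL$ has $2c$-connective fiber. Hence, for $c\ge2$, the map
\[
\MGL_c\longrightarrow\Omega^\infty\Sigma^{2c,c}\MGL
\]
is a map of simply connected spaces with $(2c-2)$-connected fiber. We also recall that $\MGL^{2c,c}(X)=\Omega^c(X)$ surjects onto $CH^c(X)$, and that the lowest homotopy sheaf of $\Sigma^{2c,c}\MGL$ is $\bpi_c=\mathbf K^M_c$ \cite{LM,Lev,Hoy1}.
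\end{entry}

\begin{theorem}\label{thm:stable}
Let $d=\dim X$ and $n\ge0$, and base $\Sub^c$ at the empty subscheme.
\begin{enumerate}
\item For $c\ge2$, the map $\pi_n\Sub^c(X)\to\MGL^{2c-n,c}(X)$ is bijective if $d+n\le2c-2$ and surjective if $d+n\le 2c-1$.
\item For every integer $c$, possibly $\le 0$, and all $m\gg0$, we have $\pi_n\Sub^{c+m}(X\times Q_{2m})\cong\MGL^{2c-n,c}(X)$.
\end{enumerate}
\end{theorem}

\begin{proof}
The cohomology of $X$ with coefficients in a strictly $\A^1$-invariant sheaf vanishes above degree $d$. So (1) follows from Theorem~\ref{thm:main} and Paragraph~\ref{par:freudenthal} by obstruction theory.

Since $Q_{2m}\simeq S^{2m,m}$ \cite{ADF}, the same vanishing holds for $X\times Q_{2m}$ above degree $d+m$. For $m\gg0$ we have $d+m+n\le2(c+m)-2$. The same argument then identifies the left side of (2) with
\[
\MGL^{2(c+m)-n,c+m}(X\times Q_{2m})=\MGL^{2c-n,c}(X)\oplus\MGL^{2(c+m)-n,c+m}(X).
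\]
The last summand vanishes once $c+m-n>d$, because $\MGL$ is connective.
\end{proof}

\subsection{The middle dimension}

\begin{theorem}\label{thm:middle}
Assume $k$ is algebraically closed of characteristic $0$. If $\dim X\le2c$, then every class in $CH^c(X)$ is smooth.
\end{theorem}

\begin{proof}
For $c=1$ this is Bertini's theorem. By Theorem~\ref{thm:stable}(1), we may assume $c\geq2$ and that $X$ is connected of dimension $d=2c$. Lift the given class to $\MGL^{2c,c}(X)$. By Paragraph~\ref{par:freudenthal}, the lift determines a map $X\to\tau_{\le2c-2}\MGL_c$. Its composite with the map to $\tau_{\le c}\MGL_c=K(\mathbf K^M_c,c)$ is the given class. By Theorem~\ref{thm:criterion}, it suffices to lift this map to $\MGL_c$. The only obstruction lies in $H^d(X,\mathbf A)$, where $\mathbf A=\bpi_{2c-1}\MGL_c$. We show that this group vanishes.

By the Gersten resolution, it is generated by the images of the groups $H^d_x(X,\mathbf A)\cong\mathbf A_{-d}(k)$, where $x$ runs over the closed points. Moreover $\mathbf A_{-d}(k)=\Hom(\mathbf K^{MW}_d,\mathbf A)$ \cite[Theorem 3.37]{Mor}. The image of an element $a$ at $x$ is $a_*[x]$, where $[x]\in H^d(X,\mathbf K^{MW}_d)$. Since $k$ is algebraically closed, the latter group is $CH_0(X)$, which is divisible because $X$ is affine. On the other hand, $a$ is torsion by Lemma~\ref{lem:torsion} below. Hence $a_*[x]=0$.
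\end{proof}

\begin{lem}\label{lem:torsion}
If $k$ is algebraically closed of characteristic $0$ and $c\ge2$, then $(\bpi_{2c-1}\MGL_c)_{-2c}(k)$ is a torsion group.
\end{lem}

\begin{proof}
For a simply connected pointed space $\mathscr X$, put
\[
G(\mathscr X)=(\bpi_{2c-1}\mathscr X)_{-2c}(k)\otimes\Q=[S^{4c-1,2c},\mathscr X]\otimes\Q.
\]
Let $\iota:S^{2c,c}\to\MGL_c$ be the Thom space of a fiber, and let $\mathscr C$ be its cofiber. We show that $G(\iota)$ is both surjective and zero.

By the Schubert decomposition and purity, $\mathscr C$ is a filtered colimit of iterated cofiber extensions of spheres $S^{2j,j}$ with $j>c$. By Paragraph~\ref{par:freudenthal}, $G(\mathscr C)$ may be computed stably. Since $-1$ is a square in $k$, rational stable homotopy is rational motivic cohomology \cite[\S2.2]{ABH}. The sphere $S^{2j,j}$ contributes $H^{2i+1,i}(k,\Q)=0$, where $i=j-2c$. Thus $G(\mathscr C)=0$. The source, target and fiber of $\iota$ are $(c-1)$-connected. The Blakers--Massey theorem \cite[\S4.3]{ABH} and the $S^1$-suspension theorem \cite[Theorem 6.61]{Mor} therefore identify $\bpi_{2c-2}$ of the fiber with $\bpi_{2c-1}\mathscr C$. Since contraction is exact, $G(\iota)$ is surjective.

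The Suslin matrices give a map $S^{2c,c}\to BGL$ with $c$-th Chern class $m=\pm(c-1)!$ \cite[\S4.4]{ABH}. It lifts to $BSL_c$, because $SL/SL_c$ is $(c-1)$-connected. Its composite with the zero section $BSL_c\to\MGL_c$ is $m\iota$, as $[S^{2c,c},\MGL_c]=\mathbf K^M_0(k)$ is detected by the Thom class. The degree $m$ self-map of $S^{2c,c}$ is a rational equivalence. So the image of $G(\iota)$ lies in the image of $G(BSL_c)$. By \cite[Theorems 3 and 5]{AFH}, $SL_c$ is rationally equivalent to $\prod_{i=2}^cK(\Z(i),2i-1)$. Hence $G(BSL_c)$ is a sum of motivic cohomology groups of the negative weights $i-2c$, and it vanishes.
\end{proof}

\end{document}
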